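\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Enc}{Enc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title{On the Price of Non-Monotonicity\\ in Constrained Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much harder it can be to maximize a non-monotone submodular function than a monotone one under the same down-closed constraint. The two problems have been compared for many particular constraints, but to our knowledge no constant bound was known in general. We show that the answer is exactly a factor of $4$. First, every $\alpha$-approximation algorithm for monotone objectives, called once as a black box, yields a randomized $4\alpha$-approximation for all non-negative submodular objectives. Second, the factor cannot be lowered, even for directed cut functions: for every $\epsilon>0$ there is a class of constraints for which the monotone problem has a constant ratio $\alpha$ and the non-monotone problem is NP-hard to approximate within $(4-\epsilon)\alpha$. For black-box reductions the same bound holds unconditionally, for every fixed $\alpha>1$. We also prove that the monotone closure of a non-negative submodular function is always within a factor $4$ of a monotone submodular function, and that this is again optimal. As a consequence, guarantees for Nash social welfare, maximin shares and max-min allocation extend to non-monotone valuations. Our starting point is the idea of Amanatidis, Birmpas and Markakis of splitting the ground set into two sides on which a symmetric objective is monotone.
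\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the problem of maximizing a non-negative submodular function $f$ over a down-closed family $\cF$ of feasible sets. When a new type of constraint is investigated, the first algorithms usually assume that $f$ is non-decreasing. This excludes directed and undirected cuts, mutual information, and many objectives that penalize redundancy. The assumption is then removed by a second algorithm or a second analysis, tailored to the constraint. This was the case for matroids \cite{CCPV11,BF24} and, recently, for intersections of matroids \cite{FW26}.

In these examples the approximation ratio deteriorates only by a constant factor, and one would like to know whether there is a general reason for this. Gupta et al.~\cite{GRST10} initiated a line of work that converts algorithms for monotone objectives into algorithms for non-monotone ones. Such conversions need more from the given algorithm than its ratio. Typically its output $S$ must compete with $f(S\cup O)$ for every feasible $O$, even when $f$ is not monotone. Greedy algorithms have this property, but an arbitrary algorithm need not. The following question, implicit in that line of work, has therefore remained unanswered.

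\begin{quote}
\emph{Does every approximation algorithm for monotone submodular maximization imply one for non-monotone submodular maximization, under the same down-closed constraint and with a constant loss? If so, what is the best constant?}
\end{quote}

The loss is at least $2$. Indeed, without constraints the monotone problem is trivial, while a ratio below $2$ for the non-monotone problem takes exponentially many value queries \cite{FMV11}. We know of no larger separation. Down-closedness is needed: over the bases of a matroid the monotone problem has a constant ratio \cite{CCPV11} and the non-monotone problem has none \cite{Vondrak13}.

For \emph{symmetric} objectives, a positive answer is suggested by the work of Amanatidis, Birmpas and Markakis \cite{ABM17} on procurement auctions. They observe that a local optimum $X$ of the unconstrained problem splits the ground set into two sides, with $f$ non-decreasing on each. One side holds half of the optimal value, so it suffices to run a monotone algorithm on both. They treat a budget constraint, but given an exact local optimum the argument works for every down-closed family. They also point out an obstacle to the most obvious general approach: the monotone closure $\hat f(S)=\max_{T\subseteq S}f(T)$ need not be submodular.
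\medskip

\noindent{\bf Contribution:}
We show that the answer to the question is positive and that the best constant is $4$.
\begin{itemize}
\item In Section \ref{sec:core} we turn any $\alpha$-approximation for non-decreasing submodular objectives into a randomized $4\alpha$-approximation for non-negative submodular objectives. The reduction makes one call and never inspects the constraint. We also construct a non-decreasing submodular $g$ with $\hat f/4\le g\le\hat f$.
\item In Section \ref{sec:first} we show that the factor $4$ in this approximation of $\hat f$ is optimal. We then prove that for every fixed $\alpha>1$, no black-box reduction achieves ratio $(4-\epsilon)\alpha$ without exponentially many calls.
\item In Section \ref{sec:np} we remove the black-box restriction. We give a class of constraints, with membership decidable in polynomial time, for which the monotone problem has ratio $\alpha$ and ratio $(4-\epsilon)\alpha$ is NP-hard for directed cuts.
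\item In Section \ref{sec:alloc} we apply the reduction to allocation problems. For non-monotone submodular valuations given by value oracles we obtain, among other things, a $(16+\epsilon)$-approximation for Nash social welfare when items may be left unallocated.
\end{itemize}

Table \ref{tab:results} compares these results with what we know from the literature. They concern the worst case over all constraints. For well-studied constraints such as matroids, specialized algorithms lose much less than a factor $4$, and we claim no improvement there.

On the technical side, we keep the plan of \cite{ABM17}: choose a side $X$ without looking at the constraint, and solve a monotone problem on it. Without symmetry there may be no useful side on which $f$ is monotone. We therefore \emph{make} $f$ monotone on $X$, by lowering it as little as possible. This changes nothing when $X$ is a local optimum, and we show that a random $X$ retains a quarter of the value of every set. The resulting proof is short. Most of our work goes into the lower bounds, which rest on a pair of random sets. Every monotone submodular function weakly prefers the first, yet a directed cut function values the second almost four times as much as any subset of the first.

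\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c||c|c|}
\hline
 & \multicolumn{2}{c||}{loss in the approximation ratio} & \multicolumn{2}{c|}{approximating $\hat f$}\\ \cline{2-5}
 & upper bound & lower bound & upper bound & lower bound\\ \hline
Known & --$^{\,*}$ & $2$ \cite{FMV11} & --$^{\,*}$ & $>1$ \cite{ABM17}\\ \hline
This paper & $4$ & $4$ & $4$ & $4$\\ \hline
\end{tabular}
\caption{Bounds for arbitrary non-negative submodular $f$. The last two columns concern approximation by a non-decreasing submodular function. A dash means that we know of no earlier constant bound. ($*$) For symmetric $f$, an exact local optimum gives the bound $2$ by the argument of \cite{ABM17}.}
\label{tab:results}
\end{table}

\noindent{\bf Related Work:}
Under a matroid constraint the optimal ratio for monotone objectives is $e/(e-1)$ \cite{CCPV11}. For non-monotone objectives, Buchbinder and Feldman \cite{BF24} obtained the ratio $1/0.401$, and Feldman and Kuhnle \cite{FK26} ruled out ratios below $17/8$. General techniques for non-monotone objectives include repeated and subsampled greedy algorithms \cite{GRST10,FHK17} and contention resolution schemes \cite{CVZ14}. Each of them asks for some structure in the algorithm or in the constraint.

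Several of our ingredients are known. Minimizing over supersets is a classical way to make a submodular function monotone \cite{Lovasz83,Fujishige05}. Feige et al.~\cite{FMV11} proved that a uniformly random set has a quarter of the unconstrained optimum in expectation, and our Lemma \ref{lem:quarter} strengthens this. Gupta et al.~\cite{GNS17} used random subsets to handle $\hat f$ in stochastic probing. Devanur et al.~\cite{DDSSS13} wrote a set as a union of intersections of minimizers in order to approximate $f$ by a directed cut function, and our proof of Lemma \ref{lem:quarter} has a step of the same kind. Our lower bounds use acyclic digraphs with small directed cuts, whose existence is due to Alon et al.~\cite{ABGLS07}. Encoding an NP witness with a list-decodable code goes back to Kumar and Sivakumar \cite{KS99}. Dobzinski and Vondr\'ak \cite{DV12} used this idea to hide a set in a submodular objective; we hide one in the constraint.

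\section{Notation and Preliminaries}\label{sec:prelim}

Let $N$ be a ground set of $n$ elements. Set functions are non-negative and are accessed through value oracles, which return rational numbers. We write $f(Y\mid S)=f(S\cup Y)-f(S)$ and $\hat f(S)=\max_{T\subseteq S}f(T)$.

\begin{definition}
A function $f$ on $2^N$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T\subseteq N$. It is \emph{non-decreasing}, or \emph{monotone}, if $S\subseteq T$ implies $f(S)\le f(T)$.
\end{definition}

Our main non-monotone example is the \emph{directed cut function} of a digraph with non-negative arc weights. It maps $S$ to the total weight of the arcs from $S$ to $N\setminus S$. We use the following standard facts throughout.

\begin{fact}\label{fact:basic}
If $f$ is non-negative and submodular, then both $f(S\cup T)$ and $f(S\cap T)$ are at most $f(S)+f(T)$. If $g$ is non-decreasing and submodular, then $g(Y\mid S)$ is non-increasing in $S$, and it is non-decreasing, submodular and subadditive in $Y$.
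\end{fact}

A non-empty family $\cF\subseteq 2^N$ is \emph{down-closed} if it contains all subsets of its members. Let $\opt(\cF,f)=\max_{S\in\cF}f(S)$. An algorithm has \emph{ratio} $\alpha\ge1$ if it always outputs a set $S\in\cF$ and $\alpha\cdot\E f(S)\ge\opt(\cF,f)$. We assume nothing about how $\cF$ is presented.

Algorithms for a non-decreasing objective $g$ often assume that $g(\emptyset)=0$. This is no restriction, since an $\alpha$-approximate solution for $g-g(\emptyset)$ is also $\alpha$-approximate for $g$.

\begin{theorem}[Gr\"otschel et al.~\cite{GLS88}]\label{thm:sfm}
Given a value oracle for a submodular function $f$ and sets $A\subseteq X\subseteq N$, the value $\min\{f(W):A\subseteq W\subseteq X\}$ can be computed in polynomial time.
\end{theorem}

\begin{theorem}[McDiarmid \cite{McDiarmid89}]\label{thm:mcd}
Let $Z$ be a function of $k$ independent random variables, such that changing one variable changes $Z$ by at most $D>0$. For every $\tau>0$, each of the events $Z\ge \E Z+\tau$ and $Z\le \E Z-\tau$ has probability at most $\exp(-2\tau^2/(kD^2))$.
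\end{theorem}

\noindent{\bf Local Optima.}
A set $X$ is a \emph{local optimum} of $f$ if adding or removing one element does not increase its value. The observation that we generalize is the following.

\begin{lemma}[Amanatidis et al.~\cite{ABM17}]\label{lem:abm}
If $X$ is a local optimum of a submodular function $f$, then $f$ is non-decreasing on the subsets of $X$.
\end{lemma}

\begin{remark}
Without symmetry, the ground set cannot always be covered by a few sets on which $f$ is non-decreasing. Take the digraph on $[n]$ with an arc of weight $n^i$ from $i$ to every $j<i$. For $j<i$ its cut function has $f(\{i,j\})-f(\{i\})=(j-1)n^j-n^i<0$. So $f$ is not non-decreasing on any set with two or more elements.
\end{remark}

\section{The Core Idea: Making One Side Monotone}\label{sec:core}

Fix a non-negative submodular function $f$. For $X,S\subseteq N$ define
\[
g_X(S)=\min\{f(W)\ :\ S\cap X\subseteq W\subseteq X\}.
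\]
On the subsets of $X$, this is the largest non-decreasing function that does not exceed $f$. If $X$ is a local optimum, Lemma \ref{lem:abm} gives $g_X(S)=f(S\cap X)$, which is the objective used in \cite{ABM17}. Our reduction takes $X$ at random instead. Below, \textsc{Alg} is any algorithm for non-decreasing submodular objectives.
\medskip

\begin{algorithm}[H]
\DontPrintSemicolon
\NoCaptionOfAlgo
Let $X$ be a uniformly random subset of $N$\;
$S=\textsc{Alg}(\cF,g_X)$\;
\Return $S\cap X$\;
\caption{\textsc{Random-Side}$(\cF,f,\textsc{Alg})$}
\end{algorithm}
\medskip

\begin{lemma}\label{lem:gx}
For every $X$, the function $g_X$ is non-negative, non-decreasing and submodular, and it can be evaluated in polynomial time. Moreover, $g_X(S)\le f(S\cap X)$ for all $S$.
\end{lemma}

\begin{proof}
Non-negativity is inherited from $f$. Enlarging $S$ shrinks the range of the minimum, so $g_X$ is non-decreasing. Let $W$ and $W'$ attain the minimum for $S$ and $S'$. Then $W\cup W'$ is in the range for $S\cup S'$, and $W\cap W'$ is in the range for $S\cap S'$. Hence
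\[
g_X(S)+g_X(S')=f(W)+f(W')\ge f(W\cup W')+f(W\cap W')\ge g_X(S\cup S')+g_X(S\cap S').
\]
Theorem \ref{thm:sfm} gives the running time, and the choice $W=S\cap X$ gives the last claim.
\end{proof}

The set $W$ is chosen after $X$ is known, so one might fear that the minimum destroys most of the value. The next lemma shows that it does not.

\begin{lemma}\label{lem:quarter}
If $X$ is a uniformly random subset of $N$, then $\E\,g_X(T)\ge f(T)/4$ for every $T\subseteq N$.
\end{lemma}

\begin{proof}
With $\triangle$ denoting symmetric difference, consider the sets
\[
X_1=X,\qquad X_2=X\,\triangle\,(N\setminus T),\qquad X_3=X\,\triangle\,T,\qquad X_4=N\setminus X .
\]
Each of them is uniformly distributed. Let $W_i$ attain the minimum in $g_{X_i}(T)$, so that $T\cap X_i\subseteq W_i\subseteq X_i$.

The sets $X_1$ and $X_2$ both meet $T$ in $T\cap X$, and they are disjoint outside $T$. Therefore $W_1\cap W_2=T\cap X$. Likewise, $X_3$ and $X_4$ both meet $T$ in $T\setminus X$ and are disjoint outside $T$, so $W_3\cap W_4=T\setminus X$. By Fact \ref{fact:basic},
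\[
f(T)\le f(W_1\cap W_2)+f(W_3\cap W_4)\le\sum_{i=1}^4 f(W_i)=\sum_{i=1}^4 g_{X_i}(T).
\]
Taking expectations completes the proof.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $\cF$ be down-closed, and suppose that \textsc{Alg} has ratio $\alpha$ over $\cF$ for non-decreasing submodular objectives. Then \textsc{Random-Side} has ratio $4\alpha$ over $\cF$ for non-negative submodular objectives. It runs in polynomial time if \textsc{Alg} does.
\end{theorem}

\begin{proof}
The output is a subset of $S\in\cF$, so it is feasible. Let $O\in\cF$ maximize $f$. By Lemma \ref{lem:gx}, the guarantee of \textsc{Alg} applies to $g_X$ for each fixed $X$. Together with Lemma \ref{lem:quarter} this gives
\[
\E f(S\cap X)\ \ge\ \E\,g_X(S)\ \ge\ \frac1\alpha\,\E\,g_X(O)\ \ge\ \frac{f(O)}{4\alpha}.
\]
Each query of \textsc{Alg} to $g_X$ is answered in polynomial time.
\end{proof}

By averaging over several sides we obtain a single function that approximates $\hat f$ on all sets at once. This is the form we need in Section \ref{sec:alloc}.

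\begin{theorem}\label{thm:sandwich}
Let $f$ be non-negative and submodular.
\begin{enumerate}
\item There is a non-decreasing submodular function $g$ with $\hat f/4\le g\le\hat f$.
\item Let $\epsilon,\delta\in(0,1)$ and $m=\lceil 200\,\epsilon^{-2}(n+\ln(1/\delta))\rceil$. Draw $X_1,\dots,X_m\subseteq N$ independently and uniformly, and let $g=\frac1m\sum_j g_{X_j}$. Then $g$ is non-decreasing and submodular, and $g(S)\le\max_j f(S\cap X_j)\le \hat f(S)$ for all $S$. With probability at least $1-\delta$, we also have $g(S)\ge\hat f(S)/(4+\epsilon)$ for all $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:gx}, any average of functions $g_X$ is non-decreasing and submodular, and $0\le g_X(S)\le f(S\cap X)\le\hat f(S)$. For $T\subseteq S$ we have $\E\,g_X(S)\ge\E\,g_X(T)\ge f(T)/4$. So $g=\E\,g_X$ proves the first part.

For the second part, fix $S$ with $\hat f(S)>0$. We have $\frac14-\frac1{4+\epsilon}\ge\frac{\epsilon}{20}$. By Theorem \ref{thm:mcd} with $D=\hat f(S)/m$, the event $g(S)<\hat f(S)/(4+\epsilon)$ has probability at most $\exp(-m\epsilon^2/200)\le\delta e^{-n}$. A union bound over the $2^n$ sets finishes the proof.
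\end{proof}

\section{A First Take on Lower Bounds}\label{sec:first}

For unconstrained maximization a random set has ratio $4$, and better algorithms exist \cite{FMV11}. One may therefore expect that a more careful choice of $g$ improves Theorems \ref{thm:reduction} and \ref{thm:sandwich}. In this section we construct a digraph which shows that this is not so.

We need a weighted acyclic digraph in which no directed cut has much more than a quarter of the total weight. Such digraphs are known to exist \cite{ABGLS07}. For completeness, Appendix \ref{app:dag} proves the version below.

\begin{lemma}\label{lem:dag}
Let $d\ge1$ and $L=2^d$. There are rational weights $\pi_{ij}\ge0$, for $1\le j<i\le L$, with sum $1$, such that every $Z\subseteq[L]$ satisfies
\[
\sum_{j<i,\ i\in Z,\ j\notin Z}\pi_{ij}\ \le\ \kappa_d:=\frac14\Big(1+\frac1{\sqrt d}\Big)^2 .
\]
\end{lemma}

\noindent{\bf The Gadget.}
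Given $\gamma\in(0,1)$, choose a perfect square $d$ and a power of two $M\ge2$ with $(1-1/M)/\kappa_d\ge4-\gamma$. For $i\in[L]$, the \emph{layer} $V_i$ is the set of strings of length $i$ over $[M]$. The vertex set is $V=V_1\cup\dots\cup V_L$, and we write $s=|V|$. For all $j<i$, every $u\in V_i$ has an arc of weight $\pi_{ij}/\kappa_d$ to its prefix of length $j$. Let $f$ be the cut function of this digraph.

A \emph{branch} is the set of the $L$ non-empty prefixes of a string in $V_L$. We compare two random subsets of $V$:
\begin{itemize}
\item $P$ is a uniformly random branch;
\item $R$ equals $V_i$ with probability $q_i=M^{-i}-M^{-i-1}$, for each $i\in[L]$, and is empty with the remaining probability.
\end{itemize}
Note that $\Pr[R\ne\emptyset]\le 1/M\le1/2$.

\begin{lemma}\label{lem:gadget}
The gadget has the following properties.
\begin{enumerate}
\item[(a)] $f(S)\le1$ whenever $S$ is contained in a branch.
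\item[(b)] $\E f(R)\ge4-\gamma$.
\item[(c)] $\E\,g(R)\le\E\,g(P)$ for every non-decreasing submodular function $g$ on $2^V$.
\end{enumerate}
\end{lemma}

\begin{proof}
No arc leaves a branch, and each branch induces the digraph of Lemma \ref{lem:dag} with weights divided by $\kappa_d$. This proves (a).

No arc joins two vertices of a layer, so $f(V_i)=M^i\sum_{j<i}\pi_{ij}/\kappa_d$. Since $q_iM^i=1-1/M$, we get $\E f(R)=(1-1/M)/\kappa_d$, which proves (b).

Part (c) follows from Lov\'asz's observation \cite{Lovasz83} that, for given marginals, a distribution on nested sets minimizes the expectation of a submodular function. We give the calculation. Subtracting a constant, we may assume $g(\emptyset)=0$. Let $U_i=V_1\cup\dots\cup V_i$ and $U_0=\emptyset$. Write $P=\{u_1,\dots,u_L\}$, where $u_i$ is uniformly distributed in $V_i$. By submodularity, $g(P)\ge\sum_i g(\{u_i\}\mid U_{i-1})$. Hence
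\[
\E\,g(P)\ \ge\ \sum_{i=1}^L M^{-i}\sum_{u\in V_i}g(\{u\}\mid U_{i-1})\ \ge\ \sum_{i=1}^L M^{-i}\big(g(U_i)-g(U_{i-1})\big).
\]
In the last sum, the coefficient of $g(U_i)$ is $q_i$ for $1\le i<L$, and it is $M^{-L}\ge q_L$ for $i=L$. As $g(U_i)\ge g(V_i)\ge0$, the sum is at least $\sum_i q_i\,g(V_i)=\E\,g(R)$.
\end{proof}

\begin{theorem}\label{thm:sandwich-lb}
For every $C\in[1,4)$ there is a directed cut function $f$ such that no non-decreasing submodular function $g$ satisfies $\hat f/C\le g\le\hat f$.
\end{theorem}

\begin{proof}
Take the gadget with $\gamma<4-C$. By Lemma \ref{lem:gadget}, such a $g$ would give
\[
1\ \ge\ \E\hat f(P)\ \ge\ \E\,g(P)\ \ge\ \E\,g(R)\ \ge\ \E f(R)/C\ >\ 1. \qedhere
\]
\end{proof}

\subsection{Black-Box Reductions}\label{subsec:bb}

Theorem \ref{thm:sandwich-lb} leaves room for a reduction that makes many adaptive calls, with objectives that do not resemble $\hat f$. To rule this out, and for use in Section \ref{sec:np}, we take $k$ disjoint copies of the gadget. From here to the end of Section \ref{sec:np}, the ground set is $N=V\times[k]$, the function $f$ is the cut function of the disjoint union, and a branch is a branch of any copy. For $Y\subseteq V$ we write $Y^{(c)}=Y\times\{c\}$. Let
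\[
\cB_r=\{S\subseteq N:\ S\text{ is contained in a union of at most }r\text{ branches}\}.
\]
By Lemma \ref{lem:gadget}(a) and Fact \ref{fact:basic},
\begin{equation}\label{eq:low}
f(S)\le r\qquad\text{for all }S\in\cB_r .
\end{equation}
Our hard constraints consist of $\cB_r$ together with hidden sets that look like a sample of $R$ in each copy. We analyze them with the help of the following procedure.
\medskip

\begin{algorithm}[H]
\DontPrintSemicolon
\NoCaptionOfAlgo
$G=\emptyset$\;
\For{$i=1,\dots,t$}{Find a branch $B$ that maximizes $g(B\mid G)$, and set $G=G\cup B$\;}
\Return $G$\;
\caption{\textsc{Greedy-Branches}$(g,t)$}
\end{algorithm}

\begin{lemma}\label{lem:greedy}
Let $g$ be non-negative, non-decreasing and submodular, let $t\ge1$, and let $G\in\cB_t$ be the output of \textsc{Greedy-Branches}$(g,t)$. For every branch $B$, every $c\in[k]$ and every $Y\subseteq V$,
\[
g(B\mid G)\le\frac{g(G)}t,\qquad \E\,g(R^{(c)}\mid G)\le\frac{g(G)}t,\qquad g(Y^{(c)}\mid G)\le\frac{s\cdot g(G)}t .
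\]
In particular, if $g(G)=0$ then $g$ is identically zero.
\end{lemma}

\begin{proof}
The branch $B$ was available in each of the $t$ iterations, so each of them gained at least $g(B\mid G)$. The total gain is at most $g(G)$, which gives the first inequality. The second follows from the first and from Lemma \ref{lem:gadget}(c), applied to $Y\mapsto g(Y^{(c)}\mid G)$. The third holds because $Y^{(c)}$ is covered by at most $s$ branches. Finally, $g(N)\le g(G)+\sum_c g(V^{(c)}\mid G)$, which is zero if $g(G)=0$.
\end{proof}

An \emph{$\alpha$-oracle} for $\cF$ receives any non-negative non-decreasing submodular function $g$ on $2^N$ and returns a set $S\in\cF$ with $\alpha\cdot g(S)\ge\opt(\cF,g)$. A \emph{black-box reduction} is a randomized algorithm that accesses $\cF$ only through calls to an $\alpha$-oracle and to a membership oracle. It knows its objective explicitly and has unlimited computation time. Its guarantee must hold for every down-closed $\cF$ and every $\alpha$-oracle for $\cF$.

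\begin{theorem}\label{thm:bb}
For all $\alpha>1$ and $\epsilon\in(0,1)$ there is $\beta>0$ such that, for infinitely many $n$, no black-box reduction with at most $e^{\beta n}$ oracle calls has ratio $(4-\epsilon)\alpha$ for directed cut functions on $n$ vertices.
\end{theorem}

The proof is given in Appendix \ref{app:bb}. It adds one random set $O$, with its subsets, to $\cB_r$ for $r\approx k/\alpha$. For any fixed $g$, with overwhelming probability the oracle can answer from $\cB_r$, so the reduction never learns anything about $O$.

\section{Lower Bounds Revisited}\label{sec:np}

It is still conceivable that the factor $4$ can be beaten by looking inside the monotone algorithm, or by an unrelated algorithm for the same constraint. We now exclude this by showing that the two optimization problems themselves can be a factor $4-\epsilon$ apart.

\begin{theorem}\label{thm:np}
For every $\epsilon\in(0,1)$ there are a constant $\alpha$ and a class of succinctly described down-closed families with the following properties.
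\begin{enumerate}
\item Membership in a family of the class can be decided in polynomial time.
\item A deterministic polynomial-time algorithm has ratio $\alpha$ for all non-decreasing submodular objectives.
\item For explicitly given directed cut functions, no polynomial-time algorithm has ratio $(4-\epsilon)\alpha$ unless $\mathrm{P}=\mathrm{NP}$, and no randomized one does unless $\mathrm{RP}=\mathrm{NP}$.
\end{enumerate}
\end{theorem}

The difficulty is that the monotone algorithm must work for \emph{every} objective, including one that is concentrated on a hidden set. We let the hidden sets encode the satisfying assignments of a formula. The encoding ensures that a monotone objective which favors a hidden set too strongly also reveals it. We use the following result on Reed--Solomon codes concatenated with Hadamard codes.

\begin{theorem}[Guruswami and Sudan \cite{GS00}]\label{thm:code}
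Fix a prime power $Q$ and $\eta>0$. For every $\ell$ there is a map $\Enc:\{0,1\}^\ell\to\mathbb F_Q^{\,k}$, with $k$ polynomial in $\ell$, such that two tasks can be performed deterministically in time polynomial in $\ell$: computing $\Enc(z)$, and listing all $z$ for which $\Enc(z)$ agrees with a given word in at least $(1/Q+\eta)k$ positions.
\end{theorem}

\noindent{\bf The Construction.}
Take the gadget with $\gamma=\epsilon/2$, and define the constants
\[
a=\lceil16/\epsilon\rceil,\qquad \alpha=a+2,\qquad Q=M^{L+1},\qquad \eta=\frac1{2asQ}.
\]
Since $a\epsilon/2\ge8>2(4-\epsilon)$, we have
\begin{equation}\label{eq:gap}
(4-\gamma)\,a>(4-\epsilon)\,\alpha .
\end{equation}

We may assume that in Theorem \ref{thm:code} the length $k$ is divisible by $a$, and that each symbol occurs exactly $k/Q$ times in every codeword. To arrange this, replace a codeword $y$ by $aQ$ blocks, consisting of $a$ copies of $y+(\sigma,\dots,\sigma)$ for each $\sigma\in\mathbb F_Q$. A word that agrees with the new codeword in a $1/Q+\eta$ fraction of the positions does so within some block. It therefore suffices to undo the shifts and decode every block.

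Each $q_i$ is a multiple of $1/Q$. So there is a map $\lambda:\mathbb F_Q\to\{\emptyset,V_1,\dots,V_L\}$ such that $\lambda(\sigma)$ is distributed as $R$ when $\sigma$ is uniform. We use one copy of the gadget for each position of the code and set $r=k/a$. For $z\in\{0,1\}^\ell$ and a Boolean formula $\psi$ on $\ell$ variables, define
\[
O(z)=\bigcup_{c=1}^k\lambda(\Enc(z)_c)^{(c)},\qquad
\cF_\psi=\cB_r\cup\{S:\ S\subseteq O(z)\text{ for some $z$ that satisfies }\psi\}.
\]
The family $\cF_\psi$ is down-closed and is described by $\psi$. These families form our class.

We need to decode from weights rather than from a word. Given numbers $w_c(\sigma)\in[0,1]$, for $c\in[k]$ and $\sigma\in\mathbb F_Q$, let $\bar w_c=\frac1Q\sum_\sigma w_c(\sigma)$.

\begin{lemma}\label{lem:decode}
There is a deterministic polynomial-time procedure \textsc{Decode}$(w)$ whose output list contains every $z$ with
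\[
\sum_{c=1}^k\big(w_c(\Enc(z)_c)-\bar w_c\big)\ \ge\ \frac{k}{2as}.
\]
\end{lemma}

\begin{proof}
Take such a $z$ and let $y=\Enc(z)$. With $D(\sigma,\theta)=\{c:w_c(\sigma)>\theta\}$, the left-hand side equals
\[
\sum_{\sigma}\sum_{c}w_c(\sigma)\Big(\one[y_c=\sigma]-\frac1Q\Big)
=\sum_\sigma\int_0^1\sum_{c\in D(\sigma,\theta)}\Big(\one[y_c=\sigma]-\frac1Q\Big)\,d\theta .
\]
So for some $\sigma$ and $\theta$ the innermost sum is at least $k/(2asQ)=\eta k$. That is, $y$ equals $\sigma$ in at least $|D|/Q+\eta k$ positions of $D=D(\sigma,\theta)$. Some symbol $\sigma'$ occurs in $y$ in at least $(k-|D|)/Q$ positions outside $D$. The word that equals $\sigma$ on $D$ and $\sigma'$ elsewhere thus agrees with $y$ in at least $(1/Q+\eta)k$ positions. There are at most $Q^2(k+1)$ words of this form, and we apply Theorem \ref{thm:code} to all of them.
\end{proof}

We can now state the algorithm for non-decreasing objectives.
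\medskip

\begin{algorithm}[H]
\DontPrintSemicolon
\NoCaptionOfAlgo
$G=\textsc{Greedy-Branches}(g,r)$\;
\If{$g(G)=0$}{\Return $G$\;}
Set $w_c(\sigma)=\dfrac{r}{s\cdot g(G)}\cdot g\big(\lambda(\sigma)^{(c)}\mid G\big)$ for all $c\in[k]$ and $\sigma\in\mathbb F_Q$\;
Let $\mathcal Z$ be the set of assignments in \textsc{Decode}$(w)$ that satisfy $\psi$\;
\Return a set of largest $g$-value among $G$ and the sets $O(z)$, $z\in\mathcal Z$\;
\caption{\textsc{Greedy-or-Decode}$(\psi,g)$}
\end{algorithm}

\begin{lemma}\label{lem:mono-alg}
\textsc{Greedy-or-Decode} runs in polynomial time and has ratio $\alpha$ over $\cF_\psi$ for non-decreasing submodular objectives.
\end{lemma}

\begin{proof}
There are $O(k)$ branches, so the running time is polynomial, and all candidate outputs are feasible. By Lemma \ref{lem:greedy} we may assume that $g(G)>0$, and then $w_c(\sigma)\in[0,1]$ and $\bar w_c\le1/s$.

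Since $g$ is non-decreasing, some optimal solution is a union of at most $r$ branches or a set $O(z)$ with $z$ satisfying $\psi$. In the first case, Lemma \ref{lem:greedy} bounds its value by $g(G)+r\cdot g(G)/r=2g(G)$. In the second case, the output is optimal if $z\in\mathcal Z$. If $z\notin\mathcal Z$, then Lemma \ref{lem:decode} gives $\sum_c w_c(\Enc(z)_c)<k/s+k/(2as)$, and therefore
\begin{align*}
g(O(z))&\le g(G)+\sum_{c=1}^k g\big(\lambda(\Enc(z)_c)^{(c)}\mid G\big)\\
&\le g(G)+\frac{s\cdot g(G)}{r}\Big(\frac ks+\frac k{2as}\Big)=\Big(a+\frac32\Big)g(G)\le\alpha\cdot g(G).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:np}]
The second property is Lemma \ref{lem:mono-alg}.

For the first property, note that $S\in\cB_r$ if and only if at most $r$ elements of $S$ have no proper extension in $S$ within their copy. This is easy to test. Suppose that $S\notin\cB_r$. Then $|S|>r$, so $S$ meets more than $r/s=k/(as)$ copies. Let $w_c(\sigma)=1$ if $S$ meets copy $c$ and $\lambda(\sigma)\ne\emptyset$, and let $w_c(\sigma)=0$ otherwise. If $S\subseteq O(z)$, then each copy that meets $S$ contributes at least $1-\frac12$ to the sum in Lemma \ref{lem:decode}, and the other copies contribute zero. So $z$ appears in \textsc{Decode}$(w)$. It remains to check, for each listed $z$, whether $z$ satisfies $\psi$ and $S\subseteq O(z)$.

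For the third property we use the cut function $f$. If $\psi$ is unsatisfiable, then $\opt(\cF_\psi,f)\le r$ by \eqref{eq:low}. Suppose that $z$ satisfies $\psi$. All symbols are equally frequent in $\Enc(z)$, so Lemma \ref{lem:gadget}(b) gives
\[
\opt(\cF_\psi,f)\ \ge\ f(O(z))\ =\ k\cdot\E f(R^{(1)})\ \ge\ (4-\gamma)\,a\,r .
\]
By \eqref{eq:gap}, an algorithm with ratio $(4-\epsilon)\alpha$ then returns expected value at least $(1+\xi)r$, for a constant $\xi>0$. A deterministic algorithm thus returns a value above $r$ exactly when $\psi$ is satisfiable. All values of $f$ are $O(r)$, so a randomized algorithm returns a value above $r$ with constant probability when $\psi$ is satisfiable, and it never does otherwise.
\end{proof}

\section{Guarantees for Allocation Problems}\label{sec:alloc}

We close with problems that involve several submodular functions. Suppose that $p$ agents have non-negative submodular valuations $f_1,\dots,f_p$ on $N$, with $f_i(\emptyset)=0$. An \emph{allocation} is a tuple $(S_1,\dots,S_p)$ of disjoint subsets of $N$. Items may remain unallocated, which is the analogue of down-closedness here.

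\begin{theorem}\label{thm:alloc}
Let $\epsilon,\delta\in(0,1)$. In randomized polynomial time one can construct polynomial-time value oracles for non-decreasing submodular functions $g_1,\dots,g_p$, with $g_i(\emptyset)=0$, such that the following hold.
\begin{enumerate}
\item With probability at least $1-\delta$, we have $g_i\ge f_i/(4+\epsilon)$ for all $i$.
\item Every allocation $(S_1,\dots,S_p)$ can be turned in polynomial time into an allocation $(S'_1,\dots,S'_p)$ with $f_i(S_i')\ge g_i(S_i)$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply the second part of Theorem \ref{thm:sandwich} to each $f_i$, with failure probability $\delta/p$. Then $0\le g_i(\emptyset)\le f_i(\emptyset)=0$. Let $S_i'$ be the best for $f_i$ among the sets $S_i\cap X_j$, where $X_1,\dots,X_m$ are the sides drawn for agent $i$.
\end{proof}

The \emph{Nash social welfare} of an allocation is $(\prod_i f_i(S_i))^{1/p}$, and its \emph{max-min value} is $\min_i f_i(S_i)$. The \emph{maximin share} of agent $i$ is the maximum of $\min_j f_i(T_j)$ over all allocations $(T_1,\dots,T_p)$.

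For non-decreasing submodular valuations given by value oracles, the following can be computed in polynomial time for every fixed $\epsilon>0$: a $(4+\epsilon)$-approximation of the Nash social welfare \cite{GHLVV23}, an $O((n+p)^{\epsilon})$-approximation of the max-min value \cite{BMR25}, and an allocation that gives every agent a third of her maximin share \cite{GHSSY18}. We are not aware of earlier counterparts of these results for non-monotone submodular valuations in the value oracle model.

\begin{corollary}
For non-negative submodular valuations and every fixed $\epsilon>0$, there are randomized polynomial-time algorithms that, with high probability, find
\begin{enumerate}
\item a $(16+\epsilon)$-approximation of the Nash social welfare;
\item an $O((n+p)^\epsilon)$-approximation of the max-min value;
\item an allocation that gives every agent a $1/(12+\epsilon)$ fraction of her maximin share.
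\end{enumerate}
\end{corollary}

\begin{proof}
Run the cited algorithms on $g_1,\dots,g_p$. By the first part of Theorem \ref{thm:alloc}, each of the three benchmarks for the $g_i$ is at least a $1/(4+\epsilon)$ fraction of the same benchmark for the $f_i$. By the second part, no agent loses value when we return to the $f_i$. Rescaling $\epsilon$ gives the stated bounds.
\end{proof}

Any better guarantee for non-decreasing valuations carries over in the same way.

\section{Conclusions}\label{sec:conclusions}

Under a down-closed constraint, dropping monotonicity costs at most a factor $4$ in the approximation ratio, and there are constraints for which the cost is arbitrarily close to $4$. Some questions remain. Our reduction is randomized, whereas the local search of \cite{ABM17} is deterministic, and we do not know whether a deterministic reduction with constant loss exists without symmetry. Theorem \ref{thm:bb} assumes $\alpha>1$, so repeated calls to an \emph{exact} monotone solver might do better than $4$. Finally, evaluating $g_X$ requires access to all of $X$, so a reduction for online or streaming algorithms would need a further idea.

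\appendix

\section{Missing Proofs from Section \ref{sec:first}}

\subsection{Proof of Lemma \ref{lem:dag}}\label{app:dag}

Identify $[L]$ with $\{0,1\}^d$ in lexicographic order. Choose $t\in[d]$ uniformly, and then $x\in\{0,1\}^{t-1}$ uniformly. Let $i$ and $j$ be independent uniform extensions of $x1$ and $x0$, respectively, to length $d$. Then $j<i$, and we let $\pi_{ij}$ be the probability of obtaining the pair $(i,j)$.

Fix $Z$. For a string $x$, let $\mu(x)$ be the fraction of its extensions to length $d$ that lie in $Z$. For $|x|<d$ let $\Delta(x)=(\mu(x1)-\mu(x0))/2$. Given $t$ and $x$, the probability that $i\in Z$ and $j\notin Z$ is
\[
\mu(x1)\,(1-\mu(x0))\ \le\ \Big(\frac{\mu(x1)+1-\mu(x0)}2\Big)^2=\Big(\frac12+\Delta(x)\Big)^2 .
\]
For a uniform $y\in\{0,1\}^d$, the sequence $\mu(y_1\cdots y_t)$, $t=0,\dots,d$, is a martingale. Its $t$-th increment is $\pm\Delta(y_1\cdots y_{t-1})$, and it ends at $\one[y\in Z]$. Martingale increments are orthogonal, so
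\[
\sum_{t=1}^d\E\big[\Delta(y_1\cdots y_{t-1})^2\big]=\mathrm{Var}(\one[y\in Z])\le\frac14 .
\]
Hence $\E[\Delta(x)^2]\le1/(4d)$ for our random $t$ and $x$, and consequently $\E[\Delta(x)]\le1/(2\sqrt d)$. We conclude that
\[
\Pr[i\in Z,\ j\notin Z]\ \le\ \frac14+\frac1{2\sqrt d}+\frac1{4d}\ =\ \kappa_d ,
\]
as required. \qed

\subsection{Proof of Theorem \ref{thm:bb}}\label{app:bb}

Take the gadget with $\gamma=\epsilon/2$. Choose $\delta>0$ so small that $\alpha-\delta\ge1$ and
\begin{equation}\label{eq:delta}
\frac{4-\gamma}{\delta+1/(\alpha-\delta)}>(4-\epsilon)\,\alpha .
\end{equation}
Let $k$ be large, so that $n=sk$. Set $t=\lceil\delta k\rceil$, $b=\lceil k/(\alpha-\delta)\rceil\le k$ and $r=t+b$. Let $R_1,\dots,R_k$ be independent copies of $R$, and define
\[
O=\bigcup_{c=1}^k R_c^{(c)},\qquad \cF=\cB_r\cup 2^{O}.
\]

\begin{lemma}\label{lem:hide}
For every fixed non-negative non-decreasing submodular function $g$,
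\[
\Pr\big[g(O)>\alpha\cdot\opt(\cB_r,g)\big]\le\exp(-2\delta^4k/s^2).
\]
\end{lemma}

\begin{proof}
Let $\omega=\opt(\cB_r,g)$ and $G=\textsc{Greedy-Branches}(g,t)$. By Lemma \ref{lem:greedy} we may assume that $\omega\ge g(G)>0$.

Let $P_1,\dots,P_k$ be independent copies of $P$, and let $H=\bigcup_c P_c^{(c)}$. Replace $R_c$ by $P_c$ for one copy $c$ at a time. When the sets in the other copies are fixed, the marginal value of the union with respect to $G$ is a non-decreasing submodular function of the set in copy $c$. By Lemma \ref{lem:gadget}(c), no replacement decreases its expectation. Thus $\E\,g(O\mid G)\le\E\,g(H\mid G)$.

Now fix $H$, and write $g(H\mid G)$ as the sum of the $k$ gains obtained by adding its branches to $G$ in order. Keep only the $b$ branches with the largest gains. Dropping the others does not decrease these gains, so the kept branches add at least $\frac bk\,g(H\mid G)$ to $G$. Their union with $G$ lies in $\cB_r$. Hence $g(H\mid G)\le\frac kb(\omega-g(G))\le(\alpha-\delta)(\omega-g(G))$. As $\alpha-\delta\ge1$, we obtain
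\[
\E\,g(O\cup G)\ \le\ g(G)+(\alpha-\delta)(\omega-g(G))\ \le\ (\alpha-\delta)\,\omega .
\]

By Lemma \ref{lem:greedy}, adding $R_c^{(c)}$ to any superset of $G$ increases $g$ by an amount between $0$ and $s\omega/(\delta k)$. So changing one $R_c$ changes $g(O\cup G)$ by at most $D=s\omega/(\delta k)$. Theorem \ref{thm:mcd} with $\tau=\delta\omega$ gives $\Pr[g(O\cup G)>\alpha\omega]\le\exp(-2\delta^4k/s^2)$. The lemma follows because $g(O)\le g(O\cup G)$.
\end{proof}

For each $g$, fix a maximizer $S_g$ of $g$ over $\cB_r$. On input $g$, our oracle returns $S_g$ if $g(O)\le\alpha\cdot g(S_g)$, and it returns $O$ otherwise. Since $\opt(\cF,g)=\max\{g(S_g),g(O)\}$, this is an $\alpha$-oracle for $\cF$.

Fix the random bits of the reduction. Its \emph{reference run} is its run on the family $\cB_r$, with the oracle that always returns $S_g$. This is a valid instance, so the output of the reference run lies in $\cB_r$. The calls of the reference run do not depend on $O$, and the run on $\cF$ is identical to it unless one of these calls is answered differently. For a call to the $\alpha$-oracle, Lemma \ref{lem:hide} bounds the probability of this. A membership call is answered differently only if the queried set $S$ satisfies $S\notin\cB_r$ and $S\subseteq O$. A set $S\notin\cB_r$ meets more than $r/s$ copies, and each $R_c$ is non-empty with probability at most $1/2$. So $\Pr[S\subseteq O]\le2^{-r/s}\le 2^{-\delta k/s}$.

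For a sufficiently small constant $\beta>0$, a union bound over $e^{\beta n}$ calls shows that the two runs coincide with probability $1-e^{-\Omega(k)}$. All values of $f$ are $O(k)$. By \eqref{eq:low}, the expected value of the output, over $O$ and the random bits, is therefore at most $r+o(1)$. On the other hand, $\E\opt(\cF,f)\ge\E f(O)\ge(4-\gamma)k$ by Lemma \ref{lem:gadget}(b). A ratio that is valid for every $O$ must thus be at least $(4-\gamma)k/(r+o(1))$. As $k$ grows this tends to the left-hand side of \eqref{eq:delta}, so it exceeds $(4-\epsilon)\alpha$ for all large $k$. \qed

\end{document}
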